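\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Ht}{\operatorname{Ht}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[Theorem]{Example}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
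\title[The exact Diophantine exponent]{Diophantine approximation on homogeneous varieties: the exact exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate at which almost every point of an affine homogeneous variety of a semisimple group is approximated by $S$-integral points, whenever the connected centraliser of the connected stabiliser is a torus. This covers all symmetric varieties, all affine spherical homogeneous varieties and all semisimple adjoint orbits. The only obstruction to approximation at the pigeonhole rate is concentration of the integral points on orbits of intermediate subgroups. The result is unconditional: the only spectral input is property $(\tau)$.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Once the arithmetic points of a variety are known to be dense among its local points, one asks how large a point is needed to come within a given distance of a given target. Counting gives a lower bound. For homogeneous varieties of semisimple groups, Ghosh, Gorodnik and Nevo \cite{GGN} proved upper bounds in terms of the automorphic spectrum. The two bounds meet when the spectrum is tempered and the stabiliser is small. However, temperedness is conjectural for $\SL_2$ and false for most groups. In this paper we find the true exponent for almost every target, with no hypothesis on the spectrum.

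Let $K$ be a number field, with absolute values normalised as in the product formula. Let $G$ be a simply connected semisimple $K$-group acting linearly on affine $N$-space, and let $X$ be a closed orbit of positive dimension defined over $K$. Fix disjoint non-empty finite sets of places $S$ and $\Sigma$ whose union contains the Archimedean places. We approximate at $S$ and allow denominators at $\Sigma$. We assume throughout that every $K$-simple factor of $G$ is isotropic at some place of $\Sigma$.

Let $O$ be the ring of $(S\cup\Sigma)$-integers, and suppose that $X(O)\neq\emptyset$. By strong approximation, the closure of $X(O)$ in $X_S=\prod_{v\in S}X(K_v)$ is a finite union of open $G_S$-orbits. We fix one of them and call it $D$. Put $\Ht(z)=\prod_v\max(1,\|z\|_v)$. For $x\in D$ and $\epsilon\in(0,1]^S$, let $|\epsilon|=\prod_v\epsilon_v$ and
\begin{align*}
\omega(x,\epsilon)&=\min\{\Ht(z):\ z\in X(O),\ \|x_v-z\|_v\le\epsilon_v\text{ for }v\in S\},\\
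\kappa(x)&=\limsup_{|\epsilon|\to0}\frac{\log\omega(x,\epsilon)}{\log(1/|\epsilon|)}.
\end{align*}
The problem is to compute $\kappa(x)$ for almost every $x$.

\begin{example}\label{ex:first}
Let $X=\{Q=a\}$, where $Q$ is a non-degenerate ternary quadratic form over $K$ and $a\ne0$. In \cite[Example 1.1]{GGN} the best possible exponent $2$ is obtained under the Ramanujan--Petersson conjecture, and the exponent $18/7$ unconditionally. We prove that $\kappa(x)=2$ almost everywhere, unconditionally and over every number field.
\end{example}

We first describe the obstructions. For $z\in X(K)$, let $H_z$ be the identity component of the stabiliser of $z$. We call $Y\subset X$ \emph{special} if $Y=Lz$, where $z\in X(K)$ and $L\supset H_z$ is a connected $K$-subgroup generated by its own conjugates of $H_z$. Rational points are special. The $\epsilon$-neighbourhood of a bounded part of $Y$ has measure $O(|\epsilon|^{\codim Y})$. So points that come $\epsilon$-close to most targets cannot crowd onto few special subvarieties.

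Accordingly, let $\kappa_*(D)$ be the infimum of the numbers $\kappa$ with the following property. There is a compact $\Omega\subset D$ such that, for all small $s>0$, some probability measure $w$ on $\{z\in X(O)\cap\Omega:\Ht(z)\le s^{-\kappa}\}$ satisfies
\begin{equation}\label{eq:frostman}
w(Y)\ll s^{\codim Y}\qquad\text{for all special }Y,
\end{equation}
uniformly in $s$ and $Y$. This definition involves counting only. Distances between the points play no part in it.

\begin{Theorem}\label{th:main}
Assume that
\begin{equation}\tag{T}\label{eq:T}
\text{the identity component of the centraliser of $H_z$ in $G$ is a torus.}
\end{equation}
Then $\kappa(x)=\kappa_*(D)$ for almost every $x\in D$.
\end{Theorem}

Condition \eqref{eq:T} does not depend on $z$. It holds when $X$ is spherical, and in particular for symmetric varieties and for group varieties with their two-sided action. It holds whenever $H_z$ contains a regular semisimple element of $G$, and in particular for semisimple adjoint orbits. The stabiliser may be a torus, it may lie in a parabolic $K$-subgroup, and its isotropy representation may have arbitrary multiplicities.

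Taking $Y$ to be a point in \eqref{eq:frostman} gives the pigeonhole bound $\kappa_*(D)\ge\dim X/\mathfrak a(D)$, where
$$
\mathfrak a(D)=\sup_{\Omega\subset D\text{ compact}}\ \liminf_{T\to\infty}\frac{\log|\{z\in X(O)\cap\Omega:\ \Ht(z)\le T\}|}{\log T}.
$$
This bound can be far from the truth, even for simple $G$ (see \S\ref{ss:fail}). It is sharp when there are no intermediate subgroups, and the exponent is then usually a local quantity. Let $B_T$ be the set of $z\in G_\Sigma\cdot(X(O)\cap D)\subset X_\Sigma$ with $\prod_{v\in\Sigma}\max(1,\|z\|_v)\le T$.

\begin{Cor}\label{cor:prim}
Assume \eqref{eq:T}, and assume that the only special subvarieties are points and $X$. Then
$$
\kappa(x)=\frac{\dim X}{\mathfrak a(D)}\qquad\text{for almost every }x\in D.
$$
If moreover the groups $H_z$ have no non-trivial $K$-characters, then
$$
\mathfrak a(D)=\liminf_{T\to\infty}\frac{\log\vol(B_T)}{\log T},
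$$
where $\vol$ is the invariant measure on $X_\Sigma$.
\end{Cor}

\begin{remark}
For any connected reductive $H\subset G$, the variety $G/H$ satisfies \eqref{eq:T} once we let the semisimple part of the centraliser of $H$ act on the right. So Theorem \ref{th:main} applies to every embedding that is equivariant for this larger group, provided the new factors are isotropic over $\Sigma$. We do not treat other embeddings, non-closed orbits, infinite $\Sigma$, or the exponent that is valid for every target. All of these are also considered in \cite{GGN}.
\end{remark}

The bound of \cite{GGN} is $\kappa(x)\le\frac{\mathfrak q}{2}\cdot\frac{\dim X}{\mathfrak a(G)}$, where $\mathfrak q\ge2$ is the integrability exponent of the automorphic representation and $\mathfrak a(G)$ is the growth exponent of $G(O)$. See \cite{GGN2} for a survey. The sharp results for this problem that we know of all rest on precise spectral information. Deligne's theorem gives optimal almost covering in $\mathrm{PU}(2)$ \cite{PS}, and Sardari \cite{Sa} used theta series to treat spheres of dimension at least three. For related results on the two-sphere see \cite{BRS}. Density theorems replace temperedness in the work of Jana and Kamber \cite{JK} on $\SL_n$, and of Fr\k{a}czyk, Gorodnik and Nevo \cite{FGN} on quaternion algebras.

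Our method is different. By duality, one has to show that a thickened union of translates of the adelic period of $H=H_z$ has large volume. If it does not, then many integral points fall in the same small cell. We study these clusters modulo auxiliary primes, in three steps.
\begin{enumerate}
\item Translation by a small element of $H(\A)$ hardly changes the reduction of a cluster, while such translations have a spectral gap on the period. So the reduction is nearly invariant under the stabiliser of each of its points.
\item These stabilisers generate a $K$-subgroup $L$, and the reduction fills an $L$-orbit to any fixed depth.
\item Hence the translated periods correlate with their images under Hecke operators of $L$. A second spectral gap shows that they are spread out along a period of $L$, where \eqref{eq:frostman} bounds their density.
\end{enumerate}
The duality principle, and the final passage to almost every target, come from \cite{GGN}. Producing extra invariance and then applying a spectral gap is the strategy of \cite{EMV,EMMV,ELMW}, where the invariance comes from unipotent flows. Moving along a torus period by small ideals goes back to Linnik. The pigeonhole argument in step (1) is a form of Tao's entropy decrement \cite{T}, and the character sums are treated by Postnikov's method \cite{Po}.

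\section{Examples}

\subsection{Diophantine approximation on ternary quadrics}
We justify Example \ref{ex:first}. Here $G=\operatorname{Spin}(Q)$ and $H_z$ is a maximal torus. The special subvarieties are the rational points, the $K$-rational lines, and $X$. Fix $x_0\in X(O)\cap D$. There are $T^{1+o(1)}$ elements $\gamma\in G(O)$ that lie in a fixed bounded open subset of $G_S$ and have height at most $T$ in the adjoint representation \cite{GN}. Let $w$ be the distribution of $\gamma x_0$.

By the unit theorem, each point arises from $T^{o(1)}$ elements $\gamma$. Rational lines occur only if $G=\SL_2$, and then $\gamma$ is a matrix of height $O(T^{1/2})$. In a suitable basis, a line through $\gamma x_0$ determines one column of $\gamma$ up to $T^{o(1)}$ choices, and this leaves $T^{1/2+o(1)}$ choices for the other column. So \eqref{eq:frostman} holds with $s=T^{-1/2+o(1)}$, and $\kappa_*\le2$. The opposite inequality is the pigeonhole bound of \cite{GGN}.

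\subsection{Diophantine approximation in groups}
A $K$-simple linear group $G_0$ is a closed orbit for the two-sided action of its simply connected cover. There are no intermediate special subvarieties, so $\kappa=\dim G_0/\mathfrak a$. For instance, consider $\operatorname{SO}_{d+1}(\mathbb Z[1/p])$ in $\operatorname{SO}_{d+1}(\mathbb R)$, with $d\ge4$ even and $p\equiv1\bmod4$. The exponent is $2(d+1)/d$. The upper bound in \cite[\S2.2]{GGN} is $d+1$.

\subsection{Diophantine approximation on varieties of matrices}
Let $K=\Q$, $S=\{\infty\}$, $\Sigma=\{p\}$ and $G=\SL_d$ with $d\ge3$. In both of the following cases the stabiliser is a maximal connected $\Q$-subgroup without $\Q$-characters (for the second, see \cite{EMS}). In both, a standard local computation gives $\vol(B_T)=T^{d(d-1)/2+o(1)}$.
\begin{itemize}
\item For symmetric matrices of determinant one, $\dim X=(d-1)(d+2)/2$, and so $\kappa=1+2/d$.
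\item For matrices with a given irreducible characteristic polynomial, whose number field has no intermediate subfields, $\dim X=d(d-1)$, and so $\kappa=2$.
\end{itemize}

\subsection{Failure of the pigeonhole exponent}\label{ss:fail}
With the same $K,S,\Sigma$ and $G$, let $X=\{(u,u'):u\cdot u'=1\}$, embedded by $(u,u^{\otimes k},u')$. The stabiliser is $\SL_{d-1}$, so \eqref{eq:T} holds. The points with $u=(1,0,\dots,0)$ show that $\mathfrak a\ge d-1$, and hence $\dim X/\mathfrak a<3$. The fibres of the map $(u,u')\mapsto u$ are special of codimension $d$. The points of height at most $T$ in a compact set lie on $O(T^{d/k})$ of them. Therefore $\kappa\ge k$.

\section{Subgroups and character sums}

\subsection{Conventions}
From now on we assume \eqref{eq:T}. Fix $x_0\in X(O)\cap D$ and put $H=H_{x_0}$. This group is reductive because $X$ is affine. Let $C$ be its connected centraliser, $Z\subset C$ its connected centre, and $\tilde H$ the simply connected cover of its derived group. Let $T_H$ be a maximal $K$-torus of $H$, and let $E/K$ be a finite extension that splits $T_H$ and $C$.

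Embed $G$ in a special linear group in such a way that $G(O_v)$ preserves $O_v^N$ for all finite $v$. For a subgroup $L$ put $L(O_v)=L(K_v)\cap G(O_v)$. Let $R\supset S\cup\Sigma$ consist of all places above a large finite set of places of $\Q$, so that the groups just named have good reduction outside $R$. Write $\A=K_R\times\A^R$ and $U=\prod_{v\notin R}G(O_v)$, and let $U(\q)$ be the principal congruence subgroup of level $\q$. Normalise Haar measure so that $\Upsilon=G(K)\backslash G(\A)$ has volume one. For $g\in G(\A)$ put $\|g\|=\prod_v\max(1,\|g_v\|_v)$.

Everything below depends on a parameter $n\to\infty$, to which the symbols $O$, $o$ and $\ll$ refer. An integer, an ideal, an algebraic point or an element of $G(\A)$ is \emph{moderate} if its norm or height is at most $e^{O(n)}$. A connected $K$-subgroup is moderate if its Lie algebra is a moderate point of the Grassmannian.

\subsection{Intermediate subgroups}
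A subgroup generated by conjugates of $H$ is the closure of a product of at most $\dim G$ of them. Hence these subgroups, and the special subvarieties, have bounded degree and form finitely many algebraic families. We stratify the families and spread them out over the integers. This gives the following standard fact, which we use freely. \emph{For a moderate member of such a family, any fixed algebraic construction is given by polynomials of bounded degree with moderate coefficients, and it has good reduction at all primes that do not divide some moderate integer.}

Let $\cF$ be the set of connected $K$-subgroups $L\supset H$ that are generated by their own conjugates of $H$.

\begin{Lemma}\label{l:structure}
Let $J$ be a connected $K$-subgroup of $G$.
\begin{enumerate}
\item[(i)] If $J\supset H$ and $L$ is the normal closure of $H$ in $J$, then $J=(J\cap C)^0L$ and $L\in\cF$.
\item[(ii)] The variety $\{\gamma\in G:\gamma^{-1}H\gamma\subset J\}$ is a finite disjoint union of closed sets $C\gamma_0J$.
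\item[(iii)] If $L\in\cF$ has unipotent radical $W$, then $H$ fixes no non-zero vector of $\Lie W$, and $H$ acts non-trivially on every simple factor of $L/W$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $H$ is reductive, $H$-fixed vectors in a subquotient of $\Lie G$ lift to $\Lie C$. Applying this to $\Lie(J/L)$ gives $J=(J\cap C)^0L$. The $J$-conjugates of $H$ are therefore $L$-conjugates, which proves (i). The variety in (ii) is the preimage of the fixed locus of $H$ in $G/J$. By the same remark, this locus has the same tangent spaces as the $C$-orbits in it. So these orbits are open, hence closed and finite in number. For (iii), note that $\Lie C$ has no non-zero nilpotent elements, and that $H$ has non-trivial image in every non-trivial quotient of $L$.
\end{proof}

For $L\in\cF$ put $L^\flat=\tilde M\ltimes W$, where $\tilde M$ is the simply connected cover of the derived group of a Levi $K$-subgroup. We also write $L^\flat$ and $L^\flat(\A)$ for their images in $L$ and $L(\A)$. The quotient $L/L^\flat$ is a torus onto which $Z$ surjects, and $L(\A)/L^\flat(\A)$ is abelian.

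\begin{Lemma}\label{l:few}
Let $J$ be a moderate subgroup generated by conjugates of $H$, and let $\Delta$ be a moderate integer. Consider the moderate $\gamma\in G(K)$ such that $\gamma^{-1}H\gamma\subset J$ and $\gamma\in H(K_v)G(O_v)$ for all $v\notin R$ with $v\nmid\Delta$. Let $L_\gamma$ be the normal closure of $\gamma^{-1}H\gamma$ in $J$. Then the number of distinct cosets $\gamma L_\gamma$ is at most $\exp(O(n\log\log n/\log n))$.
\end{Lemma}

\begin{proof}
There are $O(1)$ components in Lemma \ref{l:structure}(ii). So we may restrict to one component $\mathcal C=C\gamma_0J$, where $\gamma_0$ is one of our elements. On $\mathcal C$ the group $L_\gamma=L_0$ is constant, and $\mathcal C=C\gamma_0L_0$ by Lemma \ref{l:structure}(i). The cosets $\gamma L_0$ are the fibres of a morphism
$$
\varrho:\mathcal C\to C/(C\cap\gamma_0L_0\gamma_0^{-1}),
$$
which is invariant under left multiplication by $H$. The target is a torus split over $E$. As $\mathcal C$ is closed, the coordinates of $\varrho$ and their inverses are polynomials with moderate coefficients. Enlarge $\Delta$ so that these coefficients are integral outside $\Delta$.

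For $v\notin R$ with $v\nmid\Delta$ we have $\varrho(\gamma)=\varrho(k)$ for some $k\in\mathcal C\cap G(O_v)$. So the coordinates of $\varrho(\gamma)$ are moderate elements of $E$ that are units outside $R$ and $\Delta$. There are $O(n/\log n)$ such primes, and the absolute values of the valuations there add up to $O(n)$. This allows $\exp(O(n\log\log n/\log n))$ fractional ideals. Each has $n^{O(1)}$ moderate generators.
\end{proof}

\subsection{Auxiliary primes}
Put
$$
P=\exp\big(n/\sqrt{\log n}\,\big).
$$
Then $P=e^{o(n)}$, while the bound in Lemma \ref{l:few} is $P^{o(1)}$. By the Chebotarev theorem and pigeonholing, there are at least $P^{1/2}$ rational primes in $[P,2P]$ that split completely in $E$ and whose ratios are all $1+O(1/n)$. For each of them choose a prime $\ell$ of $K$ above it and an embedding $E\subset K_\ell$. Call the resulting set $\cP$. A moderate integer is divisible by at most $O(\sqrt{\log n})$ members of $\cP$.

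Fix a cocharacter $\mu$ of $T_H$ over $E$ on which no non-zero weight of $T_H$ in $\Lie G$ vanishes. After passing to a multiple, its image in $L/W$ lifts to the product of $\tilde M$ and the centre, for every $L\in\cF$. For distinct $\ell,\ell'\in\cP$, with uniformisers $\varpi_\ell,\varpi_{\ell'}$, put
$$
\m=(\ell\ell')^c,\qquad \m_0=(\ell\ell')^{c-1},\qquad t_\m=\mu(\varpi_\ell)\,\mu(\varpi_{\ell'})^{-1}\in H(\A^R).
$$
Here $c\ge2$ is a fixed integer, so large that $U(\m_0)\subset t_\m^{\pm1}Ut_\m^{\mp1}$. A \emph{random} $\m$ means that the pair $(\ell,\ell')$ is chosen uniformly. We use two primes so that $|\chi(t_\m)|=1+o(1)$ for every $K$-character $\chi$ of $H$.

Write $|\m|$ for the norm, $O_\m=O_\ell\times O_{\ell'}$ and $G_\m=U/U(\m)$. Let $H^*_\m$ denote the image of $\tilde H(O_\m)\times Z(O_\m)$ in $H(O_\m)$, and also its image in $G_\m$. It is a normal subgroup of bounded index in $H(O_\m)$.

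\subsection{Short character sums}
Let $E_R=E\otimes_KK_R$ and $e(x)=e^{2\pi ix}$. Near $1$, a unitary character of $E_R^\times$ has the form $\chi_R(\exp x)=e(\langle\xi,x\rangle)$ with $\xi\in E_R$. Here $\langle\xi,x\rangle$ is the Archimedean trace of $\xi x$ plus the fractional parts of its $p$-adic traces. We say that $\chi_R$ has \emph{conductor at most $e^{An}$} if all components of $\xi$ can be taken of size at most $e^{An}$.

\begin{Lemma}\label{l:weyl}
Fix $A,\delta>0$. For large $n$ there is a random $\zeta\in E^\times$, of height at most $e^{\delta n}$, with the following properties. It tends to $1$ uniformly in $E_R$. For each $\m$ it is integral at $\m$, and it is a unit there with probability $1-O(1/P)$. Finally,
$$
\Ex\,[\chi_R(\zeta)\chi_\m(\zeta)]\ll 1/P
$$
for every $\chi_R$ of conductor at most $e^{An}$ and every non-trivial character $\chi_\m$ of $(O_E/\m)^\times$, extended by zero.
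\end{Lemma}

\begin{proof}
Let $B=\lceil e^{\delta'n}\rceil$, where $\delta'$ is a small multiple of $\delta$. Let $Q_1\asymp B^{1/4}$ be a power of the product of the rational primes below $R$. Let $Q_2\asymp B^{7/4}$ be a power of some other fixed prime, and put $\theta=Q_1/Q_2$. Let $d$ be a large integer depending on $A/\delta'$. Choose elements $\omega_j\in O_E$, $1\le j\le[E:\Q]$, whose $k$-th powers form a $\Q$-basis of $E$ for every $1\le k\le d$. A generic choice will do. Put
$$
\zeta=(1+\theta^2\vartheta)\prod_j(1+\theta\omega_jm_j).
$$
Here the $m_j$ are uniform in $\{1,\dots,B\}$, the element $\vartheta$ is uniform in a box of side $B$ in $O_E$, and all are independent. Only the last assertion needs proof. The expectation factorises, so it suffices to find one factor of size at most $B^{-\sigma}$, where $\sigma>0$ is small in terms of $d$.

Suppose that the factors indexed by $j$ all exceed $B^{-\sigma}$. For large $d$ the logarithmic series gives
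$$
\chi_R(1+\theta\omega_jm)=e\Big(\sum_{k=1}^d\alpha_{jk}m^k\Big)+O(1/B),\qquad
\alpha_{jk}=\big\langle\xi,(-1)^{k-1}(\theta\omega_j)^k/k\big\rangle .
$$
The function $m\mapsto\chi_\m(1+\theta\omega_jm)$ has period $B^{o(1)}$, and we expand it in additive characters. By Weyl's inequality in its inverse form \cite[Proposition 4.3]{GT}, there is a positive integer $q\le B^{O(\sigma)}$ with
\begin{equation}\label{eq:weyl}
\|q\alpha_{jk}\|_{\mathbb R/\mathbb Z}\le B^{-k+O(\sigma)}\qquad\text{for all }j\text{ and }1\le k\le d.
\end{equation}

We claim that for $1\le k\le d+1$ the finite part of $\xi\theta^k$ has denominator at most $B^{O(\sigma)}$, and its Archimedean part has Euclidean size at most $B^{-k+O(\sigma)}$. This holds for $k=d+1$ because $d$ is large. Assume it for $k+1$. Then the finite part of $\alpha_{jk}$ is a rational number with denominator at most $B^{1/4+O(\sigma)}$, and the Archimedean part is at most $B^{-1/2+O(\sigma)}$. So \eqref{eq:weyl} forces $q$ times the finite part to be an integer. It then bounds the Archimedean part by $B^{-k+O(\sigma)}$. As the $\omega_j^k$ form a basis, the claim follows for $k$.

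The case $k=1$ shows that $\xi\theta^2$ is integral at the finite places and is $O(B^{-2})$ at the infinite ones. Hence $\chi_R(1+\theta^2\vartheta)=1+O(1/B)$. Since $1+\theta^2\vartheta$ is equidistributed modulo $\m$ up to an error $B^{-1+o(1)}$, the remaining factor is $O(B^{-1/2})$.
\end{proof}

\section{Mean ergodic theorems}

We use the following form of property $(\tau)$. It is due to Clozel \cite[Theorem 3.1]{C}, completing work of Selberg, Kazhdan and Burger--Sarnak. See \cite[Theorem 1.11]{GMO} and \cite[\S4]{EMMV} for the uniformity in the place and in the group.

\begin{Theorem}\label{th:tau}
Let $M$ be a simply connected semisimple $K$-group with a reductive model over $O_v$. Let $\lambda$ be a cocharacter over $O_v$ that is non-trivial on every absolutely simple factor. Let $\phi_1,\phi_2\in L^2(M(K)\backslash M(\A))$ be $M(O_v)$-invariant, and suppose that one of them has mean zero. Then for $j\ge1$,
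$$
|\langle\phi_1(\,\cdot\,\lambda(\varpi_v)^j),\phi_2\rangle|\ll q_v^{-c_1j}\|\phi_1\|\,\|\phi_2\|.
$$
Here $q_v$ is the order of the residue field, and $c_1>0$ and the implied constant depend only on $K$ and $\dim M$.
\end{Theorem}

For $L\in\cF$ put
$$
\Xi_L=L(K)\backslash\big(G_R\times L(\A^R)\big),\qquad \Xi=\Xi_H,
$$
with the measure induced by left Haar measure. There are natural maps $\Xi\to\Xi_L\to L(K)\backslash G(\A)\to\Upsilon$. A point of $\Xi_L$ is moderate if it has a moderate representative. Right translation by $G_R$ and by compact subgroups of $L(\A^R)$ preserves the measure. Right translation by $t_\m$ multiplies it by $1+o(1)$. For a function on $\Xi_L$ or on $L(K)\backslash G(\A)$ define
$$
\Pi_L\phi(g)=\int_{L^\flat(K)\backslash L^\flat(\A)}\phi(lg)\,dl,
$$
using the invariant probability measure. This is an orthogonal projection that commutes with right translations.

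A \emph{bump} is a probability density $\psi$ on $G_R$ that is supported in a fixed small neighbourhood of $1$ and has Lipschitz norm $e^{O(n)}$. We call $\phi\in L^2(\Xi_L)$ \emph{regular} if, for some $A=O(1)$,
$$
\Big\|\sup_u|\phi(\,\cdot\,u)-\phi|\Big\|_2\le e^{-n}\|\phi\|_2,
$$
where $u$ runs over the $e^{-An}$-neighbourhood of $1$ in $G_R$. Since $|\sqrt a-\sqrt b|^2\le|a-b|$, the function $\sqrt{f*\psi}$ is regular for every integrable $f\ge0$ and every bump $\psi$.

\subsection{Short averages on the period of the stabiliser}

\begin{Prop}\label{p:short}
Fix $\delta>0$. For large $n$ there is a finitely supported probability measure $\tau$ on $H(\A^R)$ with the following properties.
\begin{enumerate}
\item[(i)] On $\supp\tau$ we have $\|t\|\le e^{\delta n}$, and $|\chi(t)|=1+o(1)$ for every $K$-character $\chi$ of $H$.
\item[(ii)] For each $\m$, the event $t_\ell=t_{\ell'}=1$ has probability $1-O(1/P)$. Let $\tau_\m$ be $\tau$ conditioned on this event.
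\item[(iii)] Let $F,F_0$ be vector-valued functions on $\Xi$ of $L^2$-norm at most one, invariant under $U(\m)\cap H(\A^R)$. Suppose that $F_0$ is regular and is supported on points $hb$ with $h\in H(\A)$ and $b\in G_R$ moderate. Let $F^*$ be the average of $F$ over right translation by $H^*_\m$. Then
$$
\big|\Ex_{t\sim\tau_\m}\langle F_0(\,\cdot\,t),F\rangle\big|\le\|F^*\|+O(1/P).
$$
\end{enumerate}
\end{Prop}

\begin{proof}
Fix a place $v_0\notin R$ that splits in $E$, and a regular cocharacter $\lambda$ of $\tilde H$ over $O_{v_0}$. Let $t_0$ be the image of $\lambda(\varpi_{v_0})^j$, where $j$ is a small multiple of $\delta n$. A basis of cocharacters of $Z$ over $E$ gives norm maps $N_i:\operatorname{Res}_{E/K}\mathbb G_m\to Z$. Let $\zeta_i$ be independent copies of the element in Lemma \ref{l:weyl}, taken with a large $A$ and a small multiple of $\delta$. Let $\hat\zeta_i$ be the id\`ele that equals $\zeta_i$ at the places outside $R$ where $\zeta_i$ is not a unit, and equals $1$ elsewhere. Let $\tau$ be the law of $t_0\prod_iN_i(\hat\zeta_i)$. Then (i) and (ii) hold.

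Write $F=F^*+F_1+F_2$ orthogonally, where $F_1$ has average zero over $\tilde H(O_\m)$ and $F_2$ has average zero over $Z(O_\m)$. The function $F_1$ has mean zero on almost every $\tilde H(\A)$-orbit. So its contribution is exponentially small in $n$, by Theorem \ref{th:tau} at $v_0$.

For $F_2$ we use the spectral decomposition of $L^2(\Xi)$ under the left action of $Z(K)\backslash Z(\A)$. The left and right actions of $Z(\A^R)$ agree. For $y\in Z_R$ we have $y\cdot hb=hb\cdot b^{-1}yb$. So by regularity the spectral measure of $F_0$ is carried, up to mass $O(e^{-2n})$, by characters of conductor $e^{O(n)}$ at $R$. Every character $\chi$ in the spectrum of $F_2$ is trivial on $U(\m)\cap Z(\A^R)$ and non-trivial on $Z(O_\m)$. Since $\ell$ and $\ell'$ split in $E$, some Hecke character $\chi\circ N_i$ is ramified at $\m$. It is trivial on $E^\times$, so its value at $\hat\zeta_i$ is the complex conjugate of $\chi_R(\zeta_i)\chi_\m(\zeta_i)$, where $\chi_R$ and $\chi_\m$ are its local components. Lemma \ref{l:weyl} now shows that $F_2$ contributes $O(1/P)$.
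\end{proof}

\subsection{Hecke averages on intermediate periods}

\begin{Prop}\label{p:hecke}
There is $c_0>0$ with the following property. Let $L\in\cF$ and $\q$ be moderate. Let $\phi\in L^2(\Xi_L)$ be regular, supported on moderate points, and invariant under $U(\q)\cap L(\A^R)$. Then
$$
\Ex_\m\,|\langle\phi(\,\cdot\,t_\m),\phi\rangle|\ll\|\Pi_L\phi\|^2+P^{-c_0}\|\phi\|^2 .
$$
\end{Prop}

\begin{proof}
We may discard those $\m$ that meet $\q$ or the bad primes of $L$. Let $W=W_0\supset W_1\supset\cdots$ be the lower central series of the unipotent radical, and let $E_j$ be the left average over $W_j(K)\backslash W_j(\A)$. The decomposition
$$
\phi=\Pi_L\phi+(E_0-\Pi_L)\phi+\sum_j(E_{j+1}-E_j)\phi
$$
is orthogonal and commutes with right translation. So we may treat the terms separately. The first contributes $O(\|\Pi_L\phi\|^2)$.

On each $L^\flat(\A)$-orbit, the second term is a function of mean zero on $\tilde M(K)\backslash\tilde M(\A)$. Translation by $t_\m$ is the product of translation by the $\tilde M$-part of $\mu(\varpi_\ell)$ and of an operator of norm $1+o(1)$ that commutes with $\tilde M(K_\ell)$. By Lemma \ref{l:structure}(iii) and the choice of $\mu$, that part is non-trivial on every simple factor. So Theorem \ref{th:tau} bounds the contribution by $O(P^{-c_1}\|\phi\|^2)$.

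Now let $\phi_j=(E_{j+1}-E_j)\phi$ and $\mathcal V=W_j/W_{j+1}$. Write $e_K$ for the standard character of $K\backslash\A$. For $\xi\in\mathcal V^*(K)$ put
$$
\phi_\xi(g)=\int_{W_j(K)\backslash W_j(\A)}\phi(wg)\,e_K(-\xi(w))\,dw .
$$
By Parseval's identity,
$$
\langle\phi_j(\,\cdot\,t_\m),\phi_j\rangle=\int_{\Xi_L}\sum_{\xi\ne0}\phi_\xi(gt_\m)\overline{\phi_\xi(g)}\,dg .
$$
Let $\sigma$ be the measure $|\phi_\xi(g)|^2dg$ on pairs $(\xi,g)$ with $\xi\neq0$. By Cauchy--Schwarz, it suffices to show that the set where $\phi_\xi(gt_\m)\neq0$ has $\sigma$-measure $O(P^{-1/3}\|\phi\|^2)$ on average over $\m$.

Since $|\phi_\xi|$ is left $W_j(\A)$-invariant, we may represent each pair with $g$ moderate. Then $\xi$ is moderate too, outside a set of $\sigma$-measure $O(e^{-2n}\|\phi\|^2)$. Indeed, for $u\in W_j(\A)$ we have $\phi_\xi(g\cdot g^{-1}ug)=e_K(\xi(u))\phi_\xi(g)$. So the invariance of $\phi$ bounds the denominator of $\xi$ outside $R$. Regularity, averaged over $u$ in a ball of radius $e^{-O(n)}$ in $W_j(K_R)$, bounds its size at $R$.

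Let $\mathcal V^+$ and $\mathcal V^-$ be the sums of the positive and of the negative weight spaces of $\mu$. By Lemma \ref{l:structure}(iii) they generate $\mathcal V$ as an $H$-module. So at least one of the two polynomial maps
\begin{equation}\label{eq:poly}
l\mapsto\xi\circ\Ad(l)|_{\mathcal V^-},\qquad l\mapsto\xi\circ\Ad(l)|_{\mathcal V^+}
\end{equation}
is non-zero on $L$. For all but $O(\sqrt{\log n})$ primes of $\cP$, it remains non-zero after reduction, and $\xi$ and $g$ are integral. Suppose that $\ell,\ell'$ are not exceptional and that $\phi_\xi(gt_\m)\ne0$. Then $\xi\circ\Ad(gt_\m)$ is integral at $\ell$ and at $\ell'$. Hence the first map in \eqref{eq:poly} vanishes modulo $\ell$ at $g_\ell$, and the second vanishes modulo $\ell'$ at $g_{\ell'}$. But $\sigma$ is right $L(O_\m)$-invariant, and these conditions hold on a proportion $O(1/P)$ of $L(O_\m)$.
\end{proof}

\section{The duality principle}

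\subsection{Translated periods}
Let $H(\A)^1$ be the common kernel of the maps $|\chi|$, for $\chi$ a $K$-character of $H$. Then $H(K)\backslash H(\A)^1$ has finite volume. Also $H(\A)=H(\A)^1\times A_H$, where $A_H$ is the group of positive real points of the maximal $K$-split subtorus of $Z$, embedded diagonally at the infinite places. Fix a continuous compactly supported probability density on $A_H$. Together with the invariant probability measure on $H(K)\backslash H(\A)^1$, it defines a random element $h\in H(K)\backslash H(\A)$.

Let $\epsilon\in[e^{-n},1]^S$. Choose bumps $\psi_\epsilon,\psi'_\epsilon\ll|\epsilon|^{-\dim G}$ whose supports have radius $O(\epsilon_v)$ at each $v\in S$. We arrange that $\psi_\epsilon(g)\ll\psi'_\epsilon(gu)$ for all $g$ and all $u\in\supp\psi_\epsilon$.

Let $\beta$ be a probability measure on moderate elements of $G_R$. For $L\in\cF$, let $\Theta_L$ be the density on $L(K)\backslash G(\A)$ of the random point $hbuk$. Here $b\sim\beta$, $u\sim\psi'_\epsilon$, $k$ is uniform in $U$, and all four factors are independent. We say that $\beta$ is \emph{$\epsilon$-flat} if
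$$
\Pi_L\Theta_L\ll1\qquad\text{uniformly in }L\in\cF.
$$
Let $\cS(\beta,\epsilon)\subset\Upsilon$ be the set where $\Theta_G>0$. The following theorem is the heart of the paper. It is proved in \S\ref{sec:local}.

\begin{Theorem}\label{th:spread}
If $\beta$ is $\epsilon$-flat, then $\vol\cS(\beta,\epsilon)\ge e^{-o(n)}$.
\end{Theorem}

We say that $\beta$ has \emph{height at most $T$} if, for every $b\in\supp\beta$, the point $b^{-1}x_0$ equals $x_0$ at $S$, is integral at $R\setminus(S\cup\Sigma)$, and satisfies $\prod_{v\in\Sigma}\max(1,\|b_v^{-1}x_0\|_v)\le T$.

We note that for $v\in R$, every coset $H(K_v)g$ in $G(K_v)$ has a representative whose norm is polynomially bounded in $\|g^{-1}x_0\|_v$. Indeed, the least norm of a representative is bounded when $g^{-1}x_0$ is, because the orbit is closed and the orbit map is open. The best bound is a semialgebraic function of one variable, and so it grows polynomially (see \cite{DD} for the $p$-adic case).

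\subsection{From integral points to flat measures}

\begin{Prop}\label{p:flat}
Let $\Omega\subset D$ be compact and let $T=e^{O(n)}$. Let $w$ be a probability measure on the points of $G(O)x_0\cap\Omega$ of height at most $T$, satisfying \eqref{eq:frostman} with $s=|\epsilon|$. Then there is an $\epsilon$-flat measure of height at most $T$.
\end{Prop}

\begin{proof}
Write $z\in\supp w$ as $z=\gamma_z^{-1}x_0$ with $\gamma_z\in G(O)$. Choose $\sigma_z$ in a fixed compact subset of $G_S$ with $\sigma_zx_0=z$, and put $g_z=\gamma_z\sigma_z\in G(\A)$. By the preceding remark, $g_z\in h_zb_zU$ with $h_z\in H_R$ and $b_z\in G_R$ moderate.

Every $K$-character $\chi$ of $H$ has a rational eigenvector $y$ in some representation of $G$. By the product formula,
$$
1\ll\prod_v\|g_z^{-1}y\|_v\le|\chi(h_z)|^{-1}e^{O(n)}.
$$
The same holds for $\chi^{-1}$. So the $A_H$-part of $h_z$ is moderate, and we absorb it into $b_z$. Thus $g_z\in H(\A)^1b_zU$. Let $\beta$ be the law of $b_z$ for $z\sim w$. It has height at most $T$.

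Fix $L\in\cF$ and put $r=\dim G-\dim L$. The image of $H(\A)^1$ in the abelian group $L(\A)/L(K)L^\flat(\A)$ carries a finite invariant measure, so its closure is compact. Let $L^+\subset L(\A)$ be the preimage of this closure. Then $L(K)$ is a lattice in $L^+$, and we give $L^+\backslash G(\A)$ the image of the measure on $L(K)\backslash G(\A)$. With respect to this measure, $\Pi_L\Theta_L$ is the density of the random point $L^+ag_zuk$, where $a$ is the $A_H$-part of $h$.

Let $e_z$ be the exponential of a uniformly random element of a fixed small ball in $\Ad(g_z^{-1})\Lie L(K_S)$. Then $g_ze_z=lg_z$ with $l\in L_S$. We claim that $l\in L^+a'$ for a bounded $a'\in A_H$. Since $\cF$ is contained in finitely many algebraic families, the abelian groups $L(K_v)/L^\flat(K_v)Z(K_v)$ have bounded exponent. So $l\in L^+A_H$ if the ball is small. The kernel of $Z\to L/L^\flat$ takes finitely many values. The elements of $A_H$ killed by all $K$-characters of $L$ lie in $L^\flat(\A)$. A basis of these characters consists of monomials of bounded degree in the eigenvalues, so their values at $l$ are bounded above and below. This proves the claim.

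It follows that the law of $L^+ag_zuk$ is at most a constant times the law of $L^+\tilde ag_ze_zuk$, where $\tilde a$ is uniform in a large fixed ball of $A_H$. Left translation by $\tilde a$ changes densities on $L^+\backslash G(\A)$ by a bounded factor. Projection from $L(K)\backslash G(\A)$ does not increase the supremum of a density. So it suffices to bound the density of $L(K)g_ze_zuk$.

For each $z$, the element $\sigma_ze_zuk$ lies in a fixed compact set, and its density is $O(|\epsilon|^{-r})$. Since $G(K)$ is discrete, the $z$ that contribute at a given point have $\gamma_z$ in $O(1)$ cosets $L(K)\gamma$, and each contributes with bounded multiplicity. For one coset these $z$ lie on $\gamma^{-1}Lx_0$, which is special of codimension $r$. By \eqref{eq:frostman} the density is $O(1)$.
\end{proof}

\subsection{From flat measures to approximation}

\begin{Prop}\label{p:approx}
Let $\beta$ be $\epsilon$-flat of height at most $T$, let $\Omega\subset D$ be compact, and let $\delta>0$. There is $c_2=c_2(\delta)>0$ such that, for all $x\in\Omega$ outside a set of measure $O(e^{-c_2n})$, some $z\in X(O)$ satisfies
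$$
\|x_v-z\|_v\ll\epsilon_v\quad(v\in S),\qquad \Ht(z)\ll e^{\delta n}T.
$$
\end{Prop}

\begin{proof}
Every $K$-simple factor of $G$ is isotropic over $\Sigma$. So by \cite{C}, some compactly supported probability measure on $G_\Sigma$ acts with norm less than one on the functions of mean zero in $L^2(\Upsilon)$. A suitable convolution power is supported on $\{\|g'\|\le e^{\delta'n}\}$ and has norm at most $e^{-c_2n}$, where $\delta'$ is a small multiple of $\delta$. Apply it to the indicator function of $\cS=\cS(\beta,\epsilon)$. The points of $\Upsilon$ that no such $g'$ moves into $\cS$ have measure at most $e^{-2c_2n}/\vol\cS$. By Theorem \ref{th:spread} this is $O(e^{-c_2n})$.

Hence, for all $g$ in a compact subset of $G_S$ outside a set of measure $O(e^{-c_2n})$, we have $G(K)gg'k'\in\cS$ for some $g'\in G_\Sigma$ with $\|g'\|\ll e^{\delta'n}$ and some $k'\in\prod_{v\notin S\cup\Sigma}G(O_v)$. This means that $\gamma gg'k'=hbuk$ for some $\gamma\in G(K)$. The rational point
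$$
z=\gamma^{-1}x_0=gg'k'k^{-1}u^{-1}b^{-1}x_0
$$
lies in $X(O)$ and has the required properties for $x=gx_0$. Since $g\mapsto gx_0$ is a submersion onto $D$, the proposition follows.
\end{proof}

\section{The local structure of translated periods}\label{sec:local}

In this section we prove Theorem \ref{th:spread}. Let $\nu$ be the law on $\Xi$ of $g=hbu$, with $b\sim\beta$ and $u\sim\psi_\epsilon$, and let $\Phi$ be its density. The measure $\nu$ is right-invariant under $H(O_v)$ for $v\notin R$. It changes by $o(1)$ in total variation under right translation by $t_\m$, or by any $t$ as in Proposition \ref{p:short}(i).

An event is \emph{likely} if its probability is $1-o(1)$. For instance, it is likely that $g$ is moderate. For random quantities we write $a\preceq b$ if it is likely that $a\le P^{o(1)}b$. We use three elementary facts about probability densities $p,p'$, evaluated at a random point of law $p$.
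\begin{enumerate}
\item[(P1)] We have $p'\preceq p$, by Markov's inequality.
\item[(P2)] If $\|p-p'\|_1=o(1)$, then $p'/p\to1$ in probability.
\item[(P3)] For $\lambda>0$ we have $\Pr(\log(p/p')>\lambda)\le(1+\Ex\log(p/p'))/\lambda$.
\end{enumerate}

For a compact open subgroup $V\subset G(\A^R)$, the \emph{cell} of $g$ at level $V$ is its image in $\Upsilon/V$. Let $f_V$ be the density of this random cell, viewed as a function on $\Upsilon$. Suppose that $V$ has $G(O_\m)$ as a direct factor, and let $V(\m)$ be the kernel of reduction modulo $\m$. The group $G(\A^R)$ acts freely on $\Upsilon$, so $\Upsilon/V(\m)\to\Upsilon/V$ is a principal $G_\m$-bundle. For $x\in G(\A)$ and $k\in G_\m$ put
$$
p^V_x(k)=\frac{f_{V(\m)}(xk)}{|G_\m|\,f_V(x)},\qquad
\bar p^V_x(k)=\frac1{|H^*_\m|}\sum_{y\in H^*_\m}p^V_x(yk).
$$
Thus $p^V_x$ is the conditional law of the cell at level $V(\m)$, given that the cell at level $V$ is that of $x$.

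\subsection{Invariance under the stabiliser}

\begin{Prop}\label{p:inv}
There is an ideal $\q$ of norm $e^{o(n)}$ such that, for $V=U(\q)$, random $\m$, $g\sim\nu$ and $k\sim p^V_g$,
$$
p^V_g(k)\preceq\bar p^V_g(k).
$$
\end{Prop}

\begin{proof}
Fix a large integer $r$ and put $\eta=r^{-1/2}$. Let $t_1,\dots,t_r$ be independent samples from the measure $\tau$ of Proposition \ref{p:short}, with $\delta=r^{-2}$. For each $t$ choose an ideal $\q(t)$ of norm $e^{O(\delta n)}$, supported where $t_v\ne1$, such that $U(\q\q(t))\subset tU(\q)t^{-1}$ for all $\q$. Put $V_j=U(\q(t_1)\cdots\q(t_j))$. Given $\m$, we condition all the $t_j$ to be trivial at $\m$. This changes probabilities by $O(r/P)$.

Let $\mathcal H(V)=-\Ex\log p^V_g(1)$. This is the conditional entropy of the cell at level $V(\m)$ given the cell at level $V$, averaged over $\m$ and the $t_j$. It lies between $0$ and $O(\log P)$. If $V''\subset V$, then the cell at level $V''(\m)$ is equivalent to the pair of cells at levels $V''$ and $V(\m)$. Therefore
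\begin{equation}\label{eq:KL}
\mathcal H(V)-\mathcal H(V'')=\Ex\log\frac{p^{V''}_g(k)}{p^V_g(k)}\ge0,\qquad\text{where }k\sim p^{V''}_g .
\end{equation}
So for some $j<r$ we have $\mathcal H(V_j)-\mathcal H(V_{j+1})\ll r^{-1}\log P$. Write
$$
V=V_j,\qquad t=t_{j+1},\qquad V'=tVt^{-1},\qquad V''=V_{j+1}\subset V\cap V'.
$$
Since $\nu$ is almost $t$-invariant, $\mathcal H(V')=\mathcal H(V)+o(\log P)$.

From now on let $k\sim p_g^{V''}$. By \eqref{eq:KL} and (P3), with probability $1-O(\eta)$,
\begin{equation}\label{eq:close}
p^{V''}_g(k)\le P^{\eta}\min\big(p^V_g(k),\,p^{V'}_g(k)\big).
\end{equation}
Put $Q(g,k)=\Phi(g)p^V_g(k)$, a probability density on $\Xi\times G_\m$. Then $Q(gt,k)$ is the expression $\Phi(g)p^{V'}_g(k)$ formed with $\nu t^{-1}$ in place of $\nu$. This expression involves three densities, evaluated at $g$ or at $gk$, and the cell of $gk$ at level $V'(\m)$ has the same law as that of $g$. So by (P2) it is likely that
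\begin{equation}\label{eq:shift}
Q(gt,k)\ge\tfrac14\Phi(g)p^{V'}_g(k).
\end{equation}

Let $\mathcal B=\{(g,k):p^V_g(k)>P^{8\eta}\bar p^V_g(k)\}$. This set does not depend on $t$. Put $F_0=\sqrt Q$ and $F=F_01_{\mathcal B}$. By \eqref{eq:close} and \eqref{eq:shift},
\begin{equation}\label{eq:lower}
\Ex\langle F_0(\,\cdot\,t),F\rangle\ge\Ex\left[1_{\mathcal B}\,\frac{\sqrt{Q(g,k)Q(gt,k)}}{\Phi(g)p^{V''}_g(k)}\right]\ge\tfrac12P^{-\eta}\big(\Pr(\mathcal B)-O(\eta)\big).
\end{equation}

For an upper bound, fix $\m$ and $V$, and view $F,F_0$ as functions on $\Xi$ with values in $L^2(G_\m)$. They are invariant under $U(\m)\cap H(\A^R)$, because this group preserves $\nu$ and normalises $V$ and $V(\m)$. In particular the level of $V$ adds no ramification. The map $\nu\mapsto Q$ commutes with $G_R$ and is $3$-Lipschitz in $L^1$. So $F_0$ is within $e^{-n}$ of the regular function $\sqrt{Q*\psi}$, for a sufficiently narrow bump $\psi$.

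For $y\in H^*_\m$ we have $F(gy,k)=F(g,yk)$. Hence $F^*\le\sqrt{\Phi\bar p^V}$, and
$$
\|F^*\|^2=\langle F,F^*\rangle\le\int_{\mathcal B}Q\,\sqrt{\bar p^V/p^V}\le P^{-4\eta}.
$$
By Proposition \ref{p:short}, the left side of \eqref{eq:lower} is $O(P^{-2\eta})$. So $\Pr(\mathcal B)\ll\eta$ for large $n$.

Finally, (P1) applied to the coset $H^*_\m k$ gives $\bar p^V_g(k)\preceq\bar p^{V''}_g(k)$. So with probability $1-O(\eta)$,
$$
p^{V''}_g(k)\le P^\eta p^V_g(k)\le P^{9\eta}\bar p^V_g(k)\le P^{10\eta}\bar p^{V''}_g(k).
$$
By Fubini's theorem this holds for some fixed choice of the $t_j$. The level of $V''$ has norm $e^{O(n/r)}$. Letting $r\to\infty$ slowly with $n$ completes the proof.
\end{proof}

\subsection{The subgroup attached to a cell}
Fix $V=U(\q)$ as in Proposition \ref{p:inv}, and put $V_L=V\cap L(\A^R)$. Let $x\in G(\A)$ with $f_V(x)>0$. Conditioned on lying in the cell of $x$, the point $g$ belongs to $H(K)\gamma xV$ for a random $\gamma\in H(K)\backslash G(K)$. The rational points $\gamma^{-1}x_0$ form the cluster mentioned in the introduction.

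Let $\alpha\to0$ slowly. Call a connected $K$-subgroup $J$ \emph{admissible} for $x$ if
$$
\Pr(\gamma^{-1}H\gamma\not\subset J\mid x)\le2^{-\dim J}\alpha .
$$
The group $G$ is admissible. If two distinct groups of the same dimension are admissible, then so is the identity component of their intersection. Hence there is a unique admissible group $J(x)$ of least dimension. It satisfies
\begin{equation}\label{eq:equiv}
J(\gamma xv)=\gamma J(x)\gamma^{-1}\qquad(\gamma\in G(K),\ v\in V).
\end{equation}
It is likely that $H\subset J(g)$. When this holds, $J(g)$ does not depend on the representative of $g\in\Xi$.

\begin{Prop}\label{p:group}
Let $g\sim\nu$, let $\m$ be random, and put $L=J(g)$.
\begin{enumerate}
\item[(i)] It is likely that $L$ is a moderate member of $\cF$.
\item[(ii)] Given the cell of $g$, its class in $\Xi_L/V_L$ has conditional probability $\succeq1$.
\item[(iii)] Given that class, its class in $\Xi_L/V_L(\m)$ has conditional probability $\preceq|\m|^{-\dim L}$.
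\item[(iv)] It is likely that $J(gt_\m)=L$.
\end{enumerate}
\end{Prop}

\begin{proof}
We work in a likely cell, with a moderate representative $x$, and write $J=J(x)$. For most $\m$ the element $x$ is integral at $\m$, and we may then take its components there to be $1$. If $\gamma$ is also integral at $\m$, then the point $g\in H(K)\gamma xV$ has $p^V_g(k)=p^V_x(k_0k)$ with $k_0\in\gamma^{-1}H(O_\m)$. Put $H^*_\gamma=\gamma^{-1}H^*_\m\gamma$. Proposition \ref{p:inv} says that, for $k\sim p_x^V$ independent of $\gamma$, it is likely that
\begin{equation}\label{eq:invgamma}
p^V_x(k)\le P^{o(1)}\,\frac{p^V_x(H^*_\gamma k)}{|H^*_\gamma|}.
\end{equation}
Call $\gamma$ \emph{good} if it is moderate and \eqref{eq:invgamma} is likely for this $\gamma$ and random $(\m,k)$. If $\alpha\to0$ slowly enough, then in a likely cell the good $\gamma$ have probability at least $1-2^{-\dim G}\alpha$.

The groups $\gamma^{-1}H\gamma\subset J$ with $\gamma$ good generate $J$, for otherwise they would generate an admissible group of smaller dimension. So there are good $\gamma_1,\dots,\gamma_r$, with $r\le\dim G$, such that the product map
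\begin{equation}\label{eq:product}
\gamma_r^{-1}H\gamma_r\times\dots\times\gamma_1^{-1}H\gamma_1\to J
\end{equation}
is dominant. In particular $J$ is moderate. The $\gamma_i$ do not depend on $\m$, so \eqref{eq:product} has good reduction at most $\m$.

We claim that
\begin{equation}\label{eq:full}
p^V_x(k)\preceq|\m|^{-\dim J}.
\end{equation}
Fix $0<\eta<1$ and a typical $\m$. Suppose that the set $\mathcal A=\{k:p^V_x(k)>P^\eta|\m|^{-\dim J}\}$ has mass at least $\eta$. Note that $|\mathcal A|\le P^{-\eta}|\m|^{\dim J}$. Remove from $\mathcal A$ those $k$ for which \eqref{eq:invgamma} fails for some $\gamma_i$. Then, as long as possible, remove the intersection with a coset $H^*_{\gamma_i}k$ whenever it carries less than a fraction $\eta/2r$ of the mass of that coset. Each coset is used at most once, so the total mass removed is at most $\eta/2+o(1)$. A non-empty set $\mathcal A'$ remains, and by \eqref{eq:invgamma},
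$$
|\mathcal A'\cap H^*_{\gamma_i}k|\ge P^{-o(1)}|H^*_{\gamma_i}|\qquad\text{for all }k\in\mathcal A'\text{ and all }i .
$$
Fix $k\in\mathcal A'$, and let $y_i\in H^*_{\gamma_i}$ be uniform and independent. Then $y_r\cdots y_1k\in\mathcal A'$ with probability at least $P^{-o(1)}$.

On the other hand, the reduction of \eqref{eq:product} is smooth at $(y_i)$ with probability $1-O(1/P)$. On the smooth locus its fibres have bounded degree and the expected dimension. So by Hensel's lemma, each value modulo $\m$ is taken there with probability $O(|\m|^{-\dim J})$. The probability that $y_r\cdots y_1k\in\mathcal A'$ is therefore $O(P^{-\eta})$. This contradiction proves \eqref{eq:full}.

Let $L'$ be the normal closure of $H$ in $J(g)$. It is a moderate member of $\cF$, by Lemma \ref{l:structure}(i). The group $L'$ and the class of $g$ in $\Xi_{L'}/V_{L'}$ are determined by $x$ and the coset $\gamma L_\gamma$. We have $\gamma\in H(K_v)G(O_v)$ whenever $v\notin R$ and $x_v$ is integral. So by Lemma \ref{l:few} there are $P^{o(1)}$ cosets to consider, and the class of $g$ has conditional probability $\succeq1$. Given this class, \eqref{eq:full} shows that its lift to level $\m$ has conditional probability $\preceq|\m|^{-\dim J}$. But there are only $O(|\m|^{\dim L'})$ lifts. Hence it is likely that $\dim L'=\dim J$, that is, $L'=L$. This proves (i), (ii) and (iii).

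For (iv), condition on $L$ and on the class of $g$ in $\Xi_L/V_L(\m_0)$, with representative $g_0$. Then $g=\gamma g_0v$ with $\gamma\in L(K)$ and $v\in V_L(\m_0)$. By (iii) and (P1), the class of $v$ modulo $\m$ has conditional probability $\preceq P^{-2\dim L}$.

Put $J_1=J(g_0t_\m)$. Since $t_\m^{-1}vt_\m\in V$, equation \eqref{eq:equiv} gives $J(gt_\m)=\gamma J_1\gamma^{-1}$. Since $g_\ell\in H(K_\ell)$, the condition $H\subset J(gt_\m)$ says that
$$
\Ad\big((g_0v)_\ell\big)\Lie H\subset\Lie J_1 .
$$
Suppose that $L\not\subset J_1$. As $L\in\cF$, this condition confines $v_\ell$ to a proper subvariety of $L$ of bounded degree. Within one class modulo $\ell^{c-1}$, such a subvariety meets $O(P^{\dim L-1})$ classes modulo $\ell^c$, as one sees by rescaling and reducing modulo $\ell$ (compare \cite{Oe}). So $v$ is confined to $O(P^{2\dim L-1})$ classes modulo $\m$, which has probability $o(1)$.

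The law of $gt_\m$ is within $o(1)$ of $\nu$, so it is likely that $H\subset J(gt_\m)$. We conclude that it is likely that $L\subset J_1$, that is, $L\subset J(gt_\m)$. The dimensions of $J(g)$ and $J(gt_\m)$ have the same law up to $o(1)$, and (iv) follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:spread}}
Suppose that $\vol\cS(\beta,\epsilon)\le e^{-3\eta n}$ for a fixed $\eta>0$ and a sequence of $n$. Then it is likely that $f_V(g)\ge e^{2\eta n}$. Let $L=J(g)$. The image of $\nu$ in $L(K)\backslash G(\A)$, averaged over $V$, has density at $g$ equal to $f_V(g)$ times the conditional probability in Proposition \ref{p:group}(ii). Since $[U:V]=e^{o(n)}$, it is likely that
\begin{equation}\label{eq:heavy}
\Theta_L(gu)\ge e^{\eta n}\qquad\text{for all }u\in\supp\psi_\epsilon .
\end{equation}

For moderate $L\in\cF$, restrict $\nu$ to those $g$ that have $J(g)=L$, are moderate in $\Xi_L$, and satisfy \eqref{eq:heavy}. These conditions depend only on the class of $g$ in $\Xi_L/V_L$. Let $\nu_L$ be the image of this restriction in $\Xi_L$. The measures $\nu_L$ have total mass $1-o(1)$. By Proposition \ref{p:group}(iv),
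\begin{equation}\label{eq:stat}
\Ex_\m\sum_L\|\nu_Lt_\m-\nu_L\|=o(1).
\end{equation}

For a compact open subgroup $V_1\subset L(\A^R)$, let $f^L_{V_1}$ be the density of $\nu_L$ averaged over $V_1$, and put $f^L=f^L_{V_L}$. If $V_L(\m)\subset V_1$, then (P1) and Proposition \ref{p:group}(iii) give
$$
f^L_{V_1}(g)\preceq f^L_{V_L(\m)}(g)\preceq f^L(g).
$$
Apply this to $V_1=V_L\cap t_\m V_Lt_\m^{-1}$ and to $t_\m^{-1}V_1t_\m$. Translating the second inequality by means of \eqref{eq:stat} and (P2), we obtain
$$
f^L_{V_1}(g)\preceq f^L(g),\qquad f^L_{V_1}(g)\preceq f^L(gt_\m).
$$
Both right-hand sides are $V_1$-invariant functions of $g$. Hence
$$
\Ex_\m\sum_L\int_{\Xi_L}\sqrt{f^L(g)f^L(gt_\m)}\,dg\ge\Ex_\m\sum_L\int\frac{\sqrt{f^L(g)f^L(gt_\m)}}{f^L_{V_1}(g)}\,d\nu_L(g)\ge P^{-o(1)}.
$$
Put $\phi_L=\sqrt{f^L*\psi_\epsilon}$, so that $\sum_L\|\phi_L\|^2\le1$. By Cauchy--Schwarz, convolving $f^L$ with $\psi_\epsilon$ does not decrease the left side. Thus
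\begin{equation}\label{eq:corr}
\Ex_\m\sum_L\langle\phi_L(\,\cdot\,t_\m),\phi_L\rangle\ge P^{-o(1)}.
\end{equation}

By \eqref{eq:heavy}, $\phi_L$ is supported where $\Theta_L\ge e^{\eta n}$. So Cauchy--Schwarz and flatness give
$$
(\Pi_L\phi_L)^2\le\Pi_L(\phi_L^2)\cdot e^{-\eta n}\,\Pi_L\Theta_L\ll e^{-\eta n}\,\Pi_L(\phi_L^2).
$$
Hence $\|\Pi_L\phi_L\|^2\ll e^{-\eta n}\|\phi_L\|^2$. Each $\phi_L$ is regular, $V_L$-invariant and supported on moderate points. By Proposition \ref{p:hecke}, the left side of \eqref{eq:corr} is $O(P^{-c_0})$. This contradiction proves the theorem. \qed

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{th:main}]
We begin with the lower bound. Suppose that $\kappa(x)<\kappa$ on a set of positive measure. Then there is a compact $\Omega_0\subset D$ of positive measure on which $\omega(x,\epsilon)\le|\epsilon|^{-\kappa}$ whenever $|\epsilon|$ is small. Given a small $s$, take $\epsilon$ with equal components and $|\epsilon|=s$. Choose an approximating point $z(x)$ of height at most $s^{-\kappa}$ for each $x\in\Omega_0$. Let $w$ be the law of $z(x)$, for $x$ uniform in $\Omega_0$.

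A special subvariety $Y$ has bounded degree. So a bounded part of $Y(K_v)$ is covered by $O(\epsilon_v^{-\dim Y})$ balls of radius $\epsilon_v$, uniformly in $Y$ (see \cite{YC} for Archimedean $v$ and \cite{Oe} for finite $v$). Thus $w(Y)\ll s^{\codim Y}$, and $\kappa_*(D)\le\kappa$. It follows that $\kappa(x)\ge\kappa_*(D)$ almost everywhere.

For the upper bound, let $\kappa>\kappa_*(D)$ and $\delta>0$. Let the $\epsilon_v$ be integral powers of $e$, and put $n=\log(1/|\epsilon|)$. Take a measure $w$ satisfying \eqref{eq:frostman} with $s=|\epsilon|$. Since $X$ is a closed orbit, $X(O)$ is a finite union of $G(O)$-orbits \cite[Theorem 5.8]{PR}. After restricting and renormalising $w$, we may assume that it is carried by one orbit $G(O)x_0$, where $x_0$ belongs to a fixed finite set.

Proposition \ref{p:flat} gives an $\epsilon$-flat measure of height at most $|\epsilon|^{-\kappa}$. Let $\Omega\subset D$ be compact. By Proposition \ref{p:approx} there is a constant $c_3$ such that
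$$
\omega(x,c_3\epsilon)\ll|\epsilon|^{-\kappa-\delta}
$$
for all $x\in\Omega$ outside a set of measure $O(e^{-c_2n})$. This bound is uniform in $\epsilon$, because our arguments apply to an arbitrary sequence of data. For each $n$ there are $n^{O(1)}$ choices of $\epsilon$. The Borel--Cantelli lemma and the monotonicity of $\omega$ now give $\kappa(x)\le\kappa+\delta$ for almost every $x\in\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:prim}]
Here \eqref{eq:frostman} only bounds the atoms of $w$, and the uniform measure is the best choice. So $\kappa_*(D)=\dim X/\mathfrak a(D)$, which is the first assertion.

Suppose that the stabilisers have no $K$-characters, and let $\mathfrak v$ be the lower limit in the statement. Then $H(K)\backslash H(\A)$ has finite volume. Let $\mathcal U$ be a small neighbourhood of $1$ in $G(\A)$. The points $z=\gamma_z^{-1}x_0\in G(O)x_0\cap\Omega$ of height at most $T$ give disjoint sets $H(K)\gamma_z\mathcal U$ of equal measure in $H(K)\backslash G(\A)$. These lie in a set of measure $O(\vol B_{O(T)})$. Hence $\mathfrak a(D)\le\mathfrak v$.

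Conversely, suppose that $\mathfrak v>0$, and put $T=|\epsilon|^{-\dim X/\mathfrak v-\delta}$. For one of the finitely many base points $x_0$, the set $B_T\cap G_\Sigma x_0$ has volume $\gg|\epsilon|^{-\dim X}$. Take the normalised invariant measure on its preimage in $H_\Sigma\backslash G_\Sigma$, and lift it to a measure $\beta$ on moderate elements of $G_\Sigma$. Then $\beta$ has height at most $T$, and
$$
\Theta_H\ll\frac{|\epsilon|^{-\dim X}}{\vol(B_T\cap G_\Sigma x_0)}\ll1,\qquad \Pi_G\Theta_G=1 .
$$
As $\cF=\{H,G\}$, the measure $\beta$ is $\epsilon$-flat. Proposition \ref{p:approx} and the Borel--Cantelli lemma give $\kappa(x)\le\dim X/\mathfrak v$ almost everywhere. So $\mathfrak a(D)\ge\mathfrak v$.
\end{proof}

\section*{Notation}
{\small
\begin{tabular}{ll}
$S$, $\Sigma$ & places of approximation, places of denominators\\
$\kappa(x)$, $\kappa_*(D)$ & Diophantine exponent, counting exponent\\
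$H$, $C$, $Z$ & connected stabiliser, its connected centraliser and centre\\
$\cF$ & $K$-subgroups generated by their own conjugates of $H$\\
$L^\flat$, $\Pi_L$ & the group $\tilde M\ltimes W$, and the average over its period\\
$n$, $P$ & the large parameter, and $\exp(n/\sqrt{\log n})$\\
$\m$, $t_\m$ & auxiliary modulus and Hecke element\\
$\Upsilon$, $\Xi_L$ & $G(K)\backslash G(\A)$ and $L(K)\backslash(G_R\times L(\A^R))$\\
$\Theta_L$ & density of the translated periods on $L(K)\backslash G(\A)$\\
$p^V_x$, $J(x)$ & reduction of the cluster at $x$, and the group attached to it\\
$a\preceq b$ & $a\le P^{o(1)}b$ with probability $1-o(1)$
\end{tabular}}

\end{document}
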